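# Sharp Liouville theorems for reaction–diffusion equations with a gradient term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in all sufficiently large dimensions, the equation $u_t-\Delta u=u^p+M|\nabla u|^{2p/(p+1)}$ has no positive entire solution for any $M>0$ and any $1<p\le\frac{N+2}{N-2}$. This range of $p$ is optimal. For steady states and for time-decreasing ancient solutions we find the exact condition in every dimension $N\ge2$, for all $p>1$ and $M\in\mathbb R$: such a solution exists if and only if a positive radial steady state exists. The stationary criterion also holds for Pucci's operators. It shows that the radial critical exponents of Felmer and Quaas are the Liouville exponents without any symmetry assumption.

## 1. Introduction and results

We study nonnegative classical solutions of
$$u_t-\Delta u=u^p+M|\nabla u|^q,\qquad p,q>1. \tag{1}$$
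A solution is *entire* if it is defined on $\mathbb R^N\times\mathbb R$. The equation is scale invariant when $q=q_*:=2p/(p+1)$. Put $p_S=(N+2)/(N-2)$, with $p_S=\infty$ if $N\le2$.

### The parabolic problem

For $M=0$, Bidaut-Véron [2] excluded positive entire solutions when $p<p_B:=N(N+2)/(N-1)^2$. Quittner [21] reached the optimal range $p<p_S$ using the variational structure, which the gradient term destroys.

For $q=q_*$ and $M\ne0$, the best results I know require $p<p_B$ and $|M|$ small. They are due to Liang and Zhang [15] for $M>0$ and to Li [14] for $M<0$. The other Liouville theorems of [15] assume $u_t\le0$, together with bounds or growth conditions on $u$.

**Theorem A.** *There is an absolute constant $N_0$ with the following property. Let $q=q_*$ and $M>0$. The only nonnegative entire solution of (1) is $u\equiv0$ in each of these cases:*

* *(a) $N\ge N_0$ and $1<p\le p_S$;*
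* *(b) $1<p<1+4/N$;*
* *(c) $M^{(p+1)/p}>N(p+1)^2/(2(p-1))$;*
* *(d) $M$ is small in terms of $N$ and $p$, and either $p<p_S$, or $p=p_S$ and $N\ge9$.*

*In each case, every nonnegative solution in $\mathcal O\times(0,T)$, for any domain $\mathcal O\subset\mathbb R^N$, satisfies*
$$u+|\nabla u|^{\frac2{p+1}}\le C(N,p,M)\Big(t^{-\frac1{p-1}}+(T-t)^{-\frac1{p-1}}+\operatorname{dist}(x,\partial\mathcal O)^{-\frac2{p-1}}\Big). \tag{2}$$

The main case is (a), which has no restriction on $M$. It is sharp, because for every $p>p_S$ there are positive steady states when $M>0$ is small [3, Theorem F]. It includes the endpoint $p=p_S$, where the conclusion fails for $M=0$.

The constant $N_0$ given by the proof is effective but very large. For $N<N_0$, the question for general entire solutions is settled here only in cases (b)–(d).

### Steady states and time-decreasing solutions

Fix $a,b>0$. Let $\sigma(t)=at$ for $t\ge0$ and $\sigma(t)=bt$ for $t<0$. For a symmetric matrix $X$ with eigenvalues $\lambda_i$, put $\mathcal M(X)=\sum_i\sigma(\lambda_i)$. We consider
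$$\mathcal M(D^2u)+u^p+M|\nabla u|^q=0\quad\text{in }\mathbb R^N. \tag{3}$$
The operator is the Laplacian if $a=b=1$. It is Pucci's maximal operator if $a>b$, and his minimal operator if $a<b$.

For the Laplacian with $M=0$, the sharp theorem is due to Gidas and Spruck [11]. For $q=q_*$, Bidaut-Véron, García-Huidobro and Véron [3] proved nonexistence for large $M$, for $p<p_S$ with $|M|$ small, and in a range where even supersolutions do not exist. Ma, Wu and Zhang [17] treated $M>0$ with $p$ up to $p_S$. Further sufficient conditions appear in [16, 22]. The radial problem is analysed in [4]. The next theorem shows that the radial problem decides the general one.

**Theorem B.** *Let $N\ge2$, $p>1$ and $M\in\mathbb R$. Assume one of the following:*

* *$q=q_*$;*
* *$1<q<q_*$, and (3) with $M=0$ has no positive radial solution. For the Laplacian this means $p<p_S$.*

*Then (3) has a nontrivial nonnegative solution if and only if it has a positive radial solution.*

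*For the Laplacian, these conditions are also equivalent to the existence of a nontrivial nonnegative solution of (1) on $\mathbb R^N\times(-\infty,0]$ with $u_t\le0$.*

No boundedness or decay is assumed. For example, by the radial result [3, Theorem F], equation (1) has no positive time-decreasing ancient solution when $M>0$, $p<p_S$ and $1<q\le q_*$.

Now take $M=0$, $N\ge3$ and $\tilde N:=1+(N-1)b/a>2$. Cutrì and Leoni [8] proved nonexistence for $p\le\tilde N/(\tilde N-2)$. Felmer and Quaas [9] found an exponent $p^*>\tilde N/(\tilde N-2)$ such that positive *radial* solutions exist exactly when $p\ge p^*$. The nonradial problem has remained open; see [18]. Theorem B solves it.

**Corollary C.** *For $p>1$, the equation $\mathcal M(D^2u)+u^p=0$ has a positive solution in $\mathbb R^N$ if and only if $p\ge p^*$.*

### Methods

Theorem B uses a two-point maximum principle, in the tradition of [1, 12]. Comparison of gradients with radial models appears in other settings in [5, 20]. The key step here is a gap for a Lipschitz constant, which lets us slide the height of the model.

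Theorem A uses pointwise inequalities when $M\ge30/N$ or $p<1+4/N$. These follow ideas of Li and Yau [13] (see [7] for the semilinear case). Case (c) uses an auxiliary function like that of Friedman and McLeod [10].

The remaining region is adjacent to $(p,M)=(p_S,0)$. There we combine a vector field of Obata and Gidas–Spruck type with a new Lyapunov functional. At $(p_S,0)$ its dissipation vanishes on the Aubin–Talenti bubbles, and the gradient term perturbs the dissipation with the favourable sign.

## 2. Reduction to bounded solutions

We call a solution *bounded* if both $u$ and $\nabla u$ are bounded. Bounded solutions on the whole space have uniform $C^{2,\gamma}$ estimates, or their parabolic analogues; see [6] for $\mathcal M$. Hence any sequence of translates has a subsequence converging locally, with the derivatives in the equation, to a solution.

**Lemma 1.** *Let $q\le q_*$. Put $M_\infty=M$ if $q=q_*$, and $M_\infty=0$ otherwise. Consider one of three problems: equation (3); equation (1) on $\mathbb R^N\times\mathbb R$; or equation (1) with $u_t\le0$ on $\mathbb R^N\times(-\infty,0]$.*

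*If the problem has an unbounded nonnegative solution, then the same problem with coefficient $M_\infty$ has a nontrivial bounded nonnegative solution. Also, if $q=q_*$ and (2) fails, then (1) has a nontrivial bounded nonnegative entire solution.*

*Proof.* This is the standard argument of [19]; compare [15, Section 4]. Put $\mathcal N=u^{(p-1)/2}+|\nabla u|^{(p-1)/(p+1)}$, and use the Euclidean or the parabolic distance.

If $\mathcal N$ is unbounded, the doubling lemma [19, Lemma 5.1] gives points $P_i=(x_i,t_i)$ such that $\lambda_i:=1/\mathcal N(P_i)\to0$ and $\mathcal N\le2/\lambda_i$ within distance $i\lambda_i$ of $P_i$. The functions
$$\lambda_i^{2/(p-1)}u(x_i+\lambda_ix,\;t_i+\lambda_i^2t)$$
solve the equation with coefficient $M\lambda_i^{(2p-q(p+1))/(p-1)}\to M_\infty$. A subsequence converges to a solution with $\mathcal N\le2$ everywhere and $\mathcal N=1$ at the origin.

If (2) fails, the doubling lemma gives such balls inside the domains of a sequence of solutions, though possibly without $\lambda_i\to0$. Since $q=q_*$, the same rescaling applies. ∎

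## 3. Proof of Theorem B

Write $n=N-1$. Assume that (3) has no positive radial solution. We first exclude nontrivial bounded nonnegative solutions.

### Step 1. Radial models

For $h>0$ and $\delta\ge0$, let $U=U_{h,\delta}$ solve
$$\sigma(U'')+(1+\delta)\,n\,\sigma(U'/r)+|U|^{p-1}U+M|U'|^q=0,\qquad U(0)=h,\quad U'(0)=0. \tag{4}$$
For small $r>0$ we have $U',U''<0$, so (4) is the usual semilinear radial equation in the real dimension $1+(1+\delta)n$. For $r>0$ it is a locally Lipschitz ODE. Thus $U$ exists, is unique, and depends continuously on the parameters in $C^1$. Moreover,
$$U''(0)=-\frac{h^p}{b(N+\delta n)}. \tag{5}$$

We have $U'<0$ as long as $U>0$, since (4) gives $U''<0$ at any zero of $U'$ in that range. The derivative cannot blow up there. Indeed, away from $r=0$ we have $|U''|\le C(1+U'^2)$, because $q<2$. Hence $(\log(1+U'^2))'\le2C|U'|$, while $\int|U'|\le h$.

So either $U$ is positive on $[0,\infty)$, or it has a first zero. At that zero $U'<0$, by uniqueness. By our assumption, every $U_{h,0}$ reaches zero.

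Suppose that $u\ge0$ is a bounded solution of (3) with $S:=\sup u>0$. After passing to a limit of translates, we may assume that $u(0)=S$.

The function $H^{-1}U_{H,0}(H^{-(p-1)/2}r)$ solves (4) with height $1$ and coefficient $MH^{(q(p+1)-2p)/2}$. This coefficient tends to $M_\infty$ as $H\to\infty$, and the limiting profile crosses zero transversally. Therefore, for large $H$, we have $|U_{H,0}'|\ge cH^{(p+1)/2}$ on the part of the first decreasing arc where $0\le U_{H,0}\le S$.

Fix $H>S$ so large that this slope exceeds $\sup|\nabla u|$. By transversality and compactness, we can fix $\delta>0$ such that $U_h:=U_{h,\delta}$ reaches zero for every $h\in[S,H]$, and the slope inequality still holds for $U_H$.

Let $\rho_h:[0,h]\to[0,\infty)$ be the inverse of $U_h$ on its first decreasing arc. It is $C^2$ on $[0,h)$. Define
$$L(h)=\sup_{\mathbb R^N}\big|\nabla(\rho_h\circ u)\big|,\qquad S<h\le H.$$
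The function $L$ is continuous, because $\rho_h'(t)$ is jointly continuous on $(S,H]\times[0,S]$. Also $L(H)<1$.

### Step 2. The gap

**Lemma 2.** *If $L(h)>1$, then $L(h)\ge1+\delta$.*

*Proof.* Put $U=U_h$ and $\varrho=\rho_h\circ u$. Since $\varrho$ is bounded and $L(h)>1$, the supremum of
$$\varrho(y)-\varrho(x)-|y-x|$$
is positive and finite, and $|y-x|$ is bounded along maximizing sequences. Passing to a limit of translates does not increase the Lipschitz constant. So we may assume that the supremum is attained at a pair $x\ne y$.

Put $d=|y-x|$, $\nu=(y-x)/d$, $r_1=\varrho(x)$ and $r_2=\varrho(y)$. Then $r_2>r_1\ge\rho_h(S)>0$, and
$$\nabla\varrho(x)=\nabla\varrho(y)=\nu.$$
Regard $X=D^2\varrho(x)$ and $Y=D^2\varrho(y)$ as quadratic forms, and let $\Pi$ be the projection onto $\nu^\perp$. The second-order condition is
$$Y[\eta]\le X[\xi]+d^{-1}|\Pi(\eta-\xi)|^2\qquad\text{for all }\xi,\eta\in\mathbb R^N. \tag{6}$$

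For $\xi\perp\nu$, let $A[\xi]=\inf_tX[\xi+t\nu]$. This is finite, by (6) with $\eta=0$. Hence either $X[\nu]>0$ or $X\nu=0$, and in both cases $A$ is a quadratic form on $\nu^\perp$. By (6),
$$Y[\eta]\le\inf_{\xi\perp\nu}\big(A[\xi]+d^{-1}|\Pi\eta-\xi|^2\big).$$
The infimum is therefore finite for every $\eta$, which forces the eigenvalues $\kappa_1,\dots,\kappa_n$ of $A$ to exceed $-1/d$. Computing the infimum gives, on $\mathbb R\nu\oplus\nu^\perp$,
$$X\ge0\oplus A,\qquad Y\le0\oplus A(I+dA)^{-1}.$$

Since $u=U(\varrho)$ and $U'<0$, it follows that
$$D^2u(x)\le U''(r_1)\oplus U'(r_1)A,\qquad D^2u(y)\ge U''(r_2)\oplus U'(r_2)A(I+dA)^{-1}.$$
At $x$ and $y$, the values of $u$ and $|\nabla u|$ agree with those of the model at $r_1$ and $r_2$.

Let $g(t)=t$ for $t\ge0$ and $g(t)=(a/b)t$ for $t<0$. Then $\sigma(U't)=bU'g(t)$. Comparing (3) with (4), and using the monotonicity of $\mathcal M$, we obtain
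$$\frac1n\sum_ig(\kappa_i)\le\frac{1+\delta}{r_1},\qquad\frac1n\sum_i\frac{g(\kappa_i)}{1+d\kappa_i}\ge\frac{1+\delta}{r_2}.$$

On $t>g(-1/d)$, the function $\Psi(t)=t/(1+d\,g^{-1}(t))$ has derivative $(1+d\,g^{-1}(t))^{-2}$. So it is increasing and concave. Jensen's inequality gives
$$\frac{1+\delta}{r_2}\le\frac1n\sum_i\Psi(g(\kappa_i))\le\Psi\Big(\frac{1+\delta}{r_1}\Big)=\frac{1+\delta}{r_1+(1+\delta)d}.$$
Thus $r_2-r_1\ge(1+\delta)d$, and so $L(h)\ge1+\delta$. ∎

### Step 3. Conclusion

By continuity and Lemma 2, $L(h)\le1$ on $(S,H]$. Hence $\rho_h(u(x))\le\rho_h(S)+|x|$. As $h\downarrow S$ we have $\rho_h(S)\to0$. Therefore $u(x)\ge U_S(|x|)$ near $0$, with equality at $0$. By (5),
$$0=\mathcal M(D^2u(0))+S^p\ge S^p\Big(1-\frac N{N+\delta n}\Big)>0.$$
This contradiction excludes nontrivial bounded nonnegative solutions.

The same argument applies with $M_\infty$ in place of $M$. By Lemma 1, there are no unbounded ones either.

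A nontrivial bounded nonnegative ancient solution with $u_t\le0$ increases, as $t\to-\infty$, to a nontrivial bounded steady state. So there is no such solution for either coefficient, and Lemma 1 again removes the boundedness assumption.

Conversely, a positive radial solution is a solution of each kind. This proves Theorem B. Corollary C follows from it and the result of [9] stated above. ∎

## 4. Pointwise parabolic inequalities

From now on $q=q_*$, $M>0$, and $\theta=q/2=p/(p+1)\in(\frac12,1)$.

By Lemma 1, Theorem A follows once we exclude nontrivial bounded nonnegative entire solutions. Let $u$ be such a solution. It is positive, by the strong maximum principle and forward uniqueness. Schauder estimates for difference quotients show that $u_t$ and $\nabla u$ are $C^{2,1}$.

For $R\ge1$, let $0\le\zeta\le1$ be a smooth cutoff supported in $B_{2R}\times(-4R^2,4R^2)$. We take $\zeta=1$ on $B_R\times(-R^2,R^2)$ and $|\nabla\zeta|^2+|D^2\zeta|+|\zeta_t|\le CR^{-2}$.

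**Proposition 3.** *No such $u$ exists in either of these cases:*

* *(i) $p<1+4/N$;*
* *(ii) $N\ge100$, $p\le p_S$ and $M\ge30/N$.*

*Proof.* Put
$$f=\log u,\quad X=|\nabla f|^2,\quad Y=u^{p-1},\quad Z=MX^\theta Y^{1-\theta},\quad W=Y+(1-\theta)Z.$$
Then $f_t=\Delta f+X+Y+Z$. Let
$$\mathcal L=\partial_t-\Delta-\big(2\nabla f+qM|\nabla u|^{q-2}\nabla u\big)\cdot\nabla.$$
Differentiating the equation gives
$$\mathcal Lf_t=(p-1)Wf_t,\qquad\mathcal LX=2(p-1)WX-2|D^2f|^2.$$

Take $2\alpha=1$ in case (i) and $2\alpha=1+3/N$ in case (ii). In both cases $c:=2\alpha/N-(p-1)/4>0$. Set
$$G=\alpha X-f_t,\qquad\Xi=-\Delta f=G+(1-\alpha)X+Y+Z.$$
Then
$$\mathcal LG\le(p-1)W(G+\alpha X)-\frac{2\alpha}N\Xi^2.$$

We claim that $4W(G+\alpha X)\le\Xi^2$ wherever $G>0$. If $\theta Z\ge(2\alpha-1)X$, then $W+(G+\alpha X)\le\Xi$, and the claim follows.

Otherwise we are in case (ii) and $Z<6X/N$. Then $(Y/X)^{1-\theta}<1/5$, so $Y<X/25$ and $W\le0.07X$. Since $\alpha\le0.515$,
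$$4W(G+\alpha X)\le\frac{0.28\,\alpha}{(1-\alpha)^2}\,\Xi^2\le\Xi^2.$$
This proves the claim. Hence $\mathcal LG\le-c\,\Xi^2$ on $\{G>0\}$.

On that set $G\le\Xi$, and the drift in $\mathcal L$ is at most $C(1+\sqrt\Xi)$. At a positive maximum of $\zeta^2G$ we therefore have
$$0\le\mathcal L(\zeta^2G)\le-c\,\zeta^2\Xi^2+CR^{-1}\Xi\,(1+\zeta\sqrt\Xi).$$
This gives $\zeta^2G\le\zeta^2\Xi\le C/R$ at that point. Letting $R\to\infty$, we obtain $G\le0$, that is,
$$u_t\ge\alpha|\nabla u|^2/u.$$
So $u$ increases, as $t\to\infty$, to a positive steady state with zero gradient. No positive constant solves (1). ∎

This proves (b).

**Proof of (c).** Put $F=u^p+M|\nabla u|^q$ and $J=u_t-F/2$. Suppose that $\inf J<0$. After passing to a limit of translates, the infimum is attained at $(0,0)$. The limit is nontrivial, hence positive.

Suppose first that $\nabla u(0,0)=0$. The $C^2$ function $\Theta=(u_t-u^p/2)(\cdot,0)$ then satisfies
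$$\Theta(x)-\Theta(0)\ge\tfrac M2|\nabla u(x,0)|^q.$$
So $|\nabla u(x,0)|^q=O(|x|^2)$. Since $q<2$, this forces $D^2u(0,0)=0$. Then $J(0,0)=F/2>0$, a contradiction.

Hence $w:=|\nabla u|>0$ at $(0,0)$. Let $\mathcal L'=\partial_t-\Delta-qMw^{q-2}\nabla u\cdot\nabla$. The Hessian of $\xi\mapsto|\xi|^q$ is at least $q(q-1)|\xi|^{q-2}I$, so differentiating (1) gives
$$\mathcal L'J\ge pu^{p-1}J+\frac{q(q-1)M}{2N}\,w^{q-2}(\Delta u)^2.$$
At the minimum point,
$$(\Delta u)^2=(F/2+|J|)^2\ge2F|J|,\qquad F\ge(u^p)^{1-1/p}(Mw^q)^{1/p}=M^{1/p}u^{p-1}w^{2-q}.$$
Therefore
$$\mathcal L'J\ge u^{p-1}|J|\Big(\frac{q(q-1)}NM^{(p+1)/p}-p\Big)>0,$$
which is impossible at a minimum. Thus $u_t\ge u^p/2$ everywhere, and $u$ cannot be entire. ∎

**Proof of (d) for $p<p_S$.** Suppose that nontrivial bounded nonnegative entire solutions exist for a sequence $M_i\to0$. Rescale and translate them so that $\sup\mathcal N=1$ and $\mathcal N(0,0)\ge\frac12$. A limit is a positive entire solution of $u_t-\Delta u=u^p$. This contradicts Quittner's theorem [21]. ∎

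## 5. A Lyapunov identity

In the rest of the paper $1+4/N\le p\le p_S$. We fix an integer $k\ge3$, assume $N\ge\max\{8,k+2\}$, and put
$$n=N-1,\qquad j=N+k-2.$$

Let $\beta=2/(p-1)\in[\frac{N-2}2,\frac N2]$. Define $v>0$ by $u^{p-1}=\frac12N\beta v^{-2}$, and put $z=|\nabla v|^2$ and $s=1+z$. Equation (1) becomes
$$vv_t=v\Delta v-\tfrac N2\Gamma(z),\qquad\Gamma=s+\chi,\qquad\chi(z)=\kappa z+mz^\theta,$$
where
$$\kappa=\frac{2(\beta+1)}N-1\in\Big[0,\frac2N\Big],\qquad m=M\Big(\frac{2\beta}N\Big)^\theta\in(0,M].$$
Primes now denote derivatives in $z$. Note that $\chi/2\le z\chi'\le\chi$. Set
$$E=vD^2v-\tfrac12\Gamma I,\qquad\tau=\operatorname{tr}E=vv_t,\qquad\nu=\frac{\nabla v}{|\nabla v|},\qquad e=\nu\cdot E\nu.$$

Let $\psi\in C^1[0,\infty)\cap C^2(0,\infty)$ satisfy $|\psi''|\le C(z^{\theta-1}+s^{k-2})$. Define
$$\omega=s^{k-1},\qquad\ell=\frac{s^k}{2k}+\psi,\qquad\mu=2\psi'=2\ell'-\omega,$$
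and the linear operator
$$\mathcal A\psi=2z\Gamma\psi''+(N\Gamma-2jz)\psi'+j\psi.$$
Since $2\theta>1$, the functions $\Gamma(|\xi|^2)$ and $\psi'(|\xi|^2)$ are $C^1$ in $\xi$. So the vector fields below are $C^1$ in $x$. Every term containing $\nu$ has a coefficient that tends to zero with $z$, and is read as zero where $\nabla v=0$.

**Lemma 4.** *With $V=v^{-j-1}(\omega E+\mu\tau I)\nabla v$, we have*
$$-\partial_t(v^{-j}\ell)+\operatorname{div}V=v^{-j-2}Q, \tag{7}$$
*where*
$$Q=\omega|E|^2+2z\omega'|E\nu|^2+\mu\tau^2+2z\mu'\tau e+\tfrac n2z\chi'\Gamma\omega+R_1e+R_2\tau,$$
$$R_1=nz\chi'\omega+z\chi\omega',\qquad R_2=\mathcal A\psi+\frac{j+k}{2k}s^k+\frac12\chi\omega.$$

*Proof.* We have $v\nabla z=(2E+\Gamma I)\nabla v$. Hence, for a function $A(z)$ and any real $i$,
$$v^{i+1}\operatorname{div}(v^{-i}A\nabla v)=A\tau+2zA'e+z\Gamma A'+\big(\tfrac N2\Gamma-iz\big)A. \tag{8}$$
Using (8) with $A=2\ell'$ and $i=j$, we get
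$$v^{j+2}\big[-\partial_t(v^{-j}\ell)+\operatorname{div}(2v^{-j}\ell'v_t\nabla v)\big]=\tau\,(2\ell'\tau+4z\ell''e+\mathcal A\ell). \tag{9}$$

Next put
$$B=\frac{E-\tau I}v=D^2v-(\Delta v)I+\frac{n\Gamma}{2v}I.$$
Then $\operatorname{div}B=\frac n2\nabla(\Gamma/v)$, so
$$v^2\operatorname{div}(B\nabla v)=|E|^2-\tau^2-\tfrac n2\Gamma\tau+nz\Gamma'e+\tfrac n2z\chi'\Gamma.$$
Also
$$v^{j+2}\,\nabla(v^{-j}\omega)\cdot B\nabla v=2z\omega'\big(|E\nu|^2-\tau e\big)+z(\Gamma\omega'-j\omega)(e-\tau).$$
These two formulas compute $\operatorname{div}(v^{-j}\omega B\nabla v)$. Adding (9) gives (7), with
$$R_1=z\big[(n\Gamma'-j)\omega+\Gamma\omega'\big],\qquad R_2=\mathcal A\ell-\tfrac n2\Gamma\omega+jz\omega-z\Gamma\omega'.$$
The stated form of $R_1$ follows from $s\omega'=(j-n)\omega$. That of $R_2$ follows from
$$\mathcal A\Big(\frac{s^k}{2k}\Big)=z\Gamma\omega'+\big(\tfrac N2\Gamma-jz\big)\omega+\frac j{2k}s^k.\qquad∎$$

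**Lemma 5.** *Suppose that $\psi$ can be chosen so that, for some $c>0$,*
$$Q\ge c\,\omega\,(|E|^2+s\chi). \tag{10}$$
*Then (1) has no positive entire solution.*

*Proof.* Constants in this proof may depend on all the parameters, but not on $R$. Take $A=2-s^k$ and $i=j+1$ in (8), and put
$$T(z)=z\Gamma A'+\big(\tfrac N2\Gamma-(j+1)z\big)A.$$
Then $T(0)=N/2$, and
$$\lim_{z\to\infty}\frac{T(z)}{z^{k+1}}=j+1-(1+\kappa)\Big(k+\frac N2\Big)\ge\frac N2-2-\frac{2k}N>0.$$
So $T\ge c's^{k+1}$ outside a compact subset of $(0,\infty)$, for some $c'>0$. On that subset $\chi$ has a positive lower bound. Moreover, for $\eta>0$,
$$\eta\,|A\tau+2zA'e|\le\tfrac c2\omega|E|^2+C\eta^2s^{k+1}.$$
Fix $\eta$ small and put $\tilde V=V+\eta v^{-j-1}A\nabla v$. Then, for some $c''>0$,
$$-\partial_t(v^{-j}\ell)+\operatorname{div}\tilde V\ge c''v^{-j-2}\omega\,(|E|+s)^2.$$
We also have $|\ell|\le Cs^k$ and $|\tilde V|\le Cv^{-j-1}\omega\sqrt s\,(|E|+s)$.

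Multiply the differential inequality by $\zeta^{j+2}$, integrate by parts, and absorb the flux term by Young's inequality. With $\Phi=(\zeta/v)^{j+2}s^{k+1}$, this gives
$$\iint\Phi\le CR^{-2}\iint(\zeta/v)^js^k\le CR^{-2}\iint\Phi^{j/(j+2)}.$$
The last step uses $s\ge1$ and $j\ge2k$. By Hölder's inequality,
$$\iint\Phi\le CR^{N-j}=CR^{2-k}.$$
Letting $R\to\infty$ gives $\iint v^{-j-2}s^{k+1}=0$, which is absurd. ∎

## 6. Construction of the functional

It remains to achieve (10). Put $\Omega=\omega+2z\omega'$. We shall use the following elementary bounds:
$$\omega|E|^2+2z\omega'|E\nu|^2\ge\Omega e^2,\qquad\tfrac n2z\chi'\Gamma\omega\ge\tfrac15Ns\chi\omega,\qquad|R_1|\le2N\chi\omega. \tag{11}$$

Let $\mathcal A_0$ be the operator $\mathcal A$ with $\chi=0$, so that $\mathcal A\psi=\mathcal A_0\psi+\chi(2z\psi''+N\psi')$. Direct calculation gives
$$\mathcal A_0s^l=-a_ls^l+b_ls^{l-1},\qquad b_l=2l(j-l+1),\quad a_l=b_l-Nl-j.$$
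Define
$$c_k=\frac{j+k}{2ka_k},\qquad c_l=\frac{b_{l+1}c_{l+1}}{a_l}\quad(0\le l<k). \tag{12}$$
The denominators are nonzero in both situations below.

### 6.1. Proof of (d) for $p=p_S$ and $N\ge9$

Here $\kappa=0$, so $\chi\le Ms$. Take $k=3$ and $\psi=\sum_{l=0}^3c_ls^l$. We have $a_3=2N-7$, $a_2=N-1$, $a_1=1$ and $a_0=-j$.

By (12), $\mathcal A_0\psi=-\frac{j+k}{2k}s^k$, and hence $|R_2|\le C(N)\chi\omega$. With $\gamma=(N+4)/(2N-7)\le13/11$, we find
$$\mu=\gamma(s^2+4s+8N),\qquad z\mu'=2\gamma(s-1)(s+2),\qquad\Omega=5s^2-4s.$$
Since $5(s-1)^2\le\Omega$ and $\gamma(s+2)^2\le\mu$, we have $(z\mu')^2\le\frac{52}{55}\mu\Omega$. So the quadratic part of $Q$ is at least a positive multiple of $\omega|E|^2$. By (11) and Young's inequality,
$$Q\ge c\,\omega|E|^2+\tfrac15Ns\chi\omega-C(N)\chi^2\omega.$$
This gives (10) for small $M$, and Lemma 5 completes the proof of (d). ∎

### 6.2. Proof of (a)

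By Proposition 3, we may assume that $1+4/N\le p\le p_S$ and $M\le30/N$. Then
$$N\chi\le2z+30z^\theta\le32s,\qquad N\chi'(1)\le32,\qquad\frac{N\chi}{1+kz}\le\frac{32}{\sqrt k}. \tag{13}$$
The last bound uses $(kz)^\theta\le1+kz$ and $\theta>\frac12$. Fix $k$ once and for all so that
$$\frac{256}{\sqrt k}+\frac{64}{k-1}\le\frac1{10}, \tag{14}$$
and put $\varepsilon=1/(k-1)$.

We now let $N\to\infty$. All symbols $O(\cdot)$ and $o(\cdot)$ are uniform in $z\ge0$ and in the admissible $p$ and $M$.

**Choice of $\psi$.** We have $b_l=2lN+O(1)$ and $a_l=(l-1)N+O(1)$. Hence $c_2,\dots,c_k$ tend to positive limits, and $2kc_k\to\varepsilon$. The polynomial $P=\sum_{l=2}^kc_ls^l$ satisfies
$$\mathcal A_0P+\frac{j+k}{2k}s^k=b_2c_2s. \tag{15}$$

The linear part of $\psi$ will have size $N$, so it must be corrected for $\chi$. Define $\phi$ by
$$\phi(0)=\phi'(0)=0,\qquad\phi''(z)=-\theta z^{\theta-1}\,\frac{1-z^{1-\theta}}{1-z}.$$
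The last fraction is continuous at $z=1$ and lies in $[0,1]$. Therefore
$$|z\phi''|\le z^\theta,\qquad|\phi'|\le z^\theta,\qquad|\phi|\le z^{1+\theta}.$$
Also $(1-z)\phi'+\phi=\theta z-z^\theta$, since both sides vanish at $0$ and have the same derivative. It follows that
$$\mathcal A\phi=N(\theta z-z^\theta)+r,\qquad r:=2z\Gamma\phi''+\big(N\chi-2(k-2)z\big)\phi'+(k-2)\phi=O(sz^\theta).$$
Since $\mathcal A(z-1)=N\chi-(k-2)s$, we obtain
$$\mathcal A(z-1+m\phi)=-\big(k-2-N\chi'(1)\big)s-N\chi'(1)+mr. \tag{16}$$

Now set
$$D=\frac{b_2c_2}{k-2-N\chi'(1)},\qquad\psi=P+D\Big(z-1+m\phi+\frac{N\chi'(1)}j\Big).$$
By (13), $D/N$ lies between two positive constants, and $Dm=O(1)$. By (15) and (16),
$$R_2=\chi\big(NP'+2zP''+\tfrac12\omega\big)+Dmr.$$

**Estimates.** Since $Dmz^\theta=O(N\chi)$, these formulas give, for large $N$,
$$\mu=(\varepsilon+o(1))\,\omega+2D+O(s^{k-2}),$$
$$z\mu'=(\varepsilon+o(1))\,z\omega'+O(s^{k-2}),$$
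$$|R_2|\le N\chi\big(\varepsilon\omega+O(s^{k-2})\big).$$

Put $\bar\mu=\varepsilon s^{k-1}+2D$. Since $D\to\infty$, we have $s^{k-2}=o(\bar\mu)$ uniformly in $s\ge1$. As $s^{k-2}\le\omega$, also $s^{k-2}=o(\sqrt{\omega\bar\mu})$. In particular $\mu=(1+o(1))\bar\mu>0$.

From $\varepsilon z\omega'\le\omega$ and $z\omega'\le\Omega/2$ we get
$$(\varepsilon z\omega')^2\le\varepsilon\omega\,\Omega/2\le\bar\mu\,\Omega/2.$$
Also $(\varepsilon\omega)^2\le\varepsilon\omega\bar\mu$. So there is an absolute constant $N_0\ge\max\{100,k+2\}$ such that, for $N\ge N_0$,
$$|z\mu'|\le\tfrac34\sqrt{\mu\Omega},\qquad\frac{R_2^2}\mu\le2\varepsilon N^2\chi^2\omega\le64\varepsilon\,Ns\chi\omega. \tag{17}$$
Finally, $\Omega\ge\omega(1+kz)/s$. So (11) and (13) give
$$\frac{2R_1^2}\Omega\le\frac{8N\chi}{1+kz}\,Ns\chi\omega\le\frac{256}{\sqrt k}\,Ns\chi\omega. \tag{18}$$

**Positivity.** By (17), $|2z\mu'\tau e|\le\frac34(\mu\tau^2+\Omega e^2)$. We use (11), complete the squares in $e$ and $\tau$, and then apply (17), (18) and (14):
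$$\begin{aligned}
Q&\ge\tfrac18\omega|E|^2+\tfrac18\Omega e^2+\tfrac14\mu\tau^2+R_1e+R_2\tau+\tfrac15Ns\chi\omega\\
&\ge\tfrac18\omega|E|^2+\tfrac15Ns\chi\omega-\frac{2R_1^2}\Omega-\frac{R_2^2}\mu\\
&\ge\tfrac18\omega|E|^2+\tfrac1{10}Ns\chi\omega.
\end{aligned}$$
This is (10), so Lemma 5 proves (a). In all four cases, estimate (2) follows from Lemma 1. This completes the proof of Theorem A. ∎
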